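\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref,enumitem}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calQ}{\mathcal{Q}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
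\newtheorem{rmk}[thm]{Remark}

\title[Metastable Stefan Problem from Kawasaki Dynamics]{The Stefan problem with supercooling and superheating as a limit of Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Giacomin and Lebowitz conjectured that the sharp interface limit of their phase segregation model is a two-phase Stefan problem. We prove this in one space dimension in the regime where the phases may be \textit{supercooled} and \textit{superheated}. The limit is then a nonlinear version of the singular two-phase Stefan problem of Baker and Shkolnikov, and it differs from the gradient flow of the convexified free energy. We show that, at every subcritical temperature, the limit problem has a unique solution, that its interfaces do not jump, and that convergence holds until two of them collide. We also obtain the same limit directly from the Ising model with Kawasaki dynamics on $N$ sites and a Kac interaction of range $\ell$, whenever $N^{9/10}\ll\ell\ll N$. The main difficulty is to exclude nucleation, whose energy cost vanishes in the limit.
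\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the limit $\veps\downarrow0$ of the Giacomin--Lebowitz equation
\begin{equation}\label{GL}
\partial_t m^\veps=\partial_x\big(\partial_x m^\veps-\sigma(m^\veps)\,J_\veps*\partial_x m^\veps\big),\qquad \sigma(m):=\beta(1-m^2),
\end{equation}
on the circle $\T=\R/\Z$. Here $\beta>1$ is the inverse temperature and $J_\veps=\veps^{-1}J(\cdot/\veps)$, where $J$ is a smooth even probability density that is supported in $[-1,1]$ and non-increasing on $[0,1]$. The unknown $m^\veps\in(-1,1)$ is a magnetization.

\medskip

Equation \eqref{GL} comes from the following particle system. Identify a spin configuration $\eta\in\{-1,1\}^{\Z/N\Z}$ with the step function $\eta^N=\sum_i\eta_i\ind_{I_i}$, where $I_i=[\frac iN,\frac{i+1}N)$. Given an interaction range $\ell$, put $\veps=\ell/N$ and
\begin{equation}\label{rates}
H(\eta)=-\frac N2\int_\T\eta^N\,J_\veps*\eta^N,\qquad c_i(\eta)=\exp\Big(\!-\frac\beta2\big(H(\eta^{i,i+1})-H(\eta)\big)\Big),
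\end{equation}
where $\eta^{i,i+1}$ is $\eta$ with the spins at $i$ and $i+1$ exchanged. In the \emph{Kawasaki dynamics} this exchange occurs at rate $N^2c_i(\eta)$. If $N\to\infty$ with $\veps$ fixed, the hydrodynamic limit is \eqref{GL} (see \cite{GL97}).

\medskip

The free energy $f$ of a homogeneous state is the even function with $f'(m)=\beta^{-1}\artanh m-m$. Its minimizers are $\pm m_\beta$, where $m_\beta=\tanh(\beta m_\beta)>0$, and $f''=1/\sigma-1$ is positive exactly when $|m|>m_*:=\sqrt{1-1/\beta}$. A magnetization is \emph{stable} if $|m|\ge m_\beta$ and \emph{metastable} if $m_*<|m|<m_\beta$. The two metastable ranges play the roles of a supercooled liquid and a superheated solid. Set
\[
\phi(m)=\int_{\pm m_\beta}^m(1-\sigma(r))\,\dd r\quad\text{for}\quad m_*<\pm m<1,\qquad\text{and}\qquad u=\phi(m).
\]
On the basis of matched asymptotics, Giacomin and Lebowitz \cite[Statement 1]{GL98} predicted that the limit of \eqref{GL} is a Stefan problem (compare \cite{Peg89} for the Cahn--Hilliard equation). In one dimension, with interfaces $z_1,\dots,z_k$, it reads
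\begin{equation}\label{Stefan}
\begin{split}
&\partial_tm=\partial_{xx}u\quad\text{off the interfaces},\\
&m(t,z_i(t)\pm)=\pm s_im_\beta,\\
&2s_im_\beta\,\dot z_i=\partial_xu(t,z_i(t)-)-\partial_xu(t,z_i(t)+),
\end{split}
\end{equation}
where $s_i\in\{-1,1\}$ is the sign of $m$ to the right of $z_i$.

\medskip

When both phases are metastable, each of them pulls the interface toward itself, and the interface need not move monotonically. Baker and Shkolnikov \cite{BS22} introduced their singular two-phase Stefan problem as a linear prototype of this situation. They constructed solutions, possibly with jumps, from particles interacting through hitting times, and they left uniqueness open. We refer to \cite{DNS22}, \cite{Mun25} for the one-phase theory. In those particle systems, as in \cite{CS96}, \cite{LV06}, the interface is part of the definition of the dynamics. Nothing in \eqref{rates} refers to an interface or to a latent heat. Two questions thus remain: does the singular problem really describe the model that motivated it, and if so, do jumps or non-uniqueness occur?

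\medskip

For the Kawasaki dynamics with a Kac potential, Giacomin \cite{Gia91} derived the first equation of \eqref{Stefan} for data lying in a single phase. Yau \cite{Yau94} studied single-phase metastability in a related Ginzburg--Landau model. Colangeli, De Masi and Presutti \cite[Section 7]{CDP17} list the derivation of \eqref{Stefan} with both phases present as an open problem. For \eqref{GL} itself, stationary solutions close to Stefan profiles are constructed in \cite{DPT11}, and the relaxation to a single equilibrium front is studied in \cite{CCO99}. Time-dependent Stefan problems have been obtained from other models with a phase transition: see \cite{Rez90}, \cite{BBR99} for spin systems, \cite{BBMN12} for the one-dimensional Cahn--Hilliard equation, and \cite{KMW24} for a conditional result on aggregation equations. In these works the limit is governed by a convex free energy, so it has no supercooling.

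\begin{defn}\label{def:strong}
A \emph{profile} is a function $m=m_\beta s+p$ on $\T$ with the following properties. The function $s$ takes the values $\pm1$ and changes sign exactly at $k\ge2$ points $z_1,\dots,z_k$, the \emph{interfaces}. The function $p\in H^1(\T)$ vanishes at the interfaces, and $m_*<sm<1$ elsewhere. We write $\gap(m)$ for the smallest distance between two interfaces.

A \emph{strong solution} of \eqref{Stefan} on $[0,T]$ is a family of profiles $m(t)$ with interfaces $z_1,\dots,z_k\in H^1(0,T)$ and constant signs $s_i$ such that $p\in C([0,T]\times\T)\cap L^\infty(0,T;H^1)$, the derivative $\partial_{xx}u$ taken off the interfaces belongs to $L^2((0,T)\times\T)$, and $\partial_tm=\partial_{xx}u$ in the sense of distributions on $(0,T)\times\T$.
\end{defn}

At scale $\veps$ an interface has the shape of the \emph{instanton} $q$, the odd increasing solution of $q=\tanh(\beta J*q)$ with limits $\pm m_\beta$. Given a profile $m_0=m_\beta s_0+p_0$, let $d_0$ be the distance to its interfaces multiplied by $s_0$. We take the initial data
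\begin{equation}\label{data}
m^\veps_0=q(d_0/\veps)+p_0,
\end{equation}
or, more generally, any data satisfying Assumption \ref{ass} below. Our main result is the following.

\begin{thm*}
Let $\beta>1$ and let $m_0$ be a profile with $k$ interfaces.
\begin{enumerate}[label=(\alph*)]
\item Problem \eqref{Stefan} has a unique strong solution $m$ starting from $m_0$, on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\gap(m(t))\to0$ as $t\uparrow T^*$. If $k=2$ and $|\int m_0|\le m_*$, then $T^*=\infty$.
\item Let $T<T^*$ and let $m^\veps$ solve \eqref{GL} with initial value $m_0^\veps$. For small $\veps$, the function $J_\veps*m^\veps(t)$ has exactly $k$ zeros for every $t\le T$, and they converge to $z_1(t),\dots,z_k(t)$ uniformly on $[0,T]$. If $d^\veps(t)$ is the signed distance to these zeros, then
\[
\sup_{t\le T}\big\|m^\veps(t)-q(d^\veps(t)/\veps)-p(t)\big\|_\infty\longrightarrow0.
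\]
\item Let $T<T^*$, let $\ell/N^{9/10}\to\infty$ and let $\veps=\ell/N\to0$. Start the Kawasaki dynamics from independent spins with $\E[\eta_i]=N\int_{I_i}m_0^\veps$. Then
\[
\sup_{t\le T}\|\eta^N(t)-m(t)\|_{H^{-1}}\longrightarrow0\quad\text{in probability}.
\]
With probability tending to one, $J_\veps*\eta^N(t)$ has exactly $k$ zeros for every $t\le T$. They converge in probability to $z_1(t),\dots,z_k(t)$, uniformly on $[0,T]$.
\end{enumerate}
\end{thm*}

\begin{rmk}
No smallness is assumed: $|m_0|$ may come arbitrarily close to the spinodal value $m_*$, on both sides of every interface. The limit is not the one predicted by equilibrium thermodynamics. Indeed, if $m_*<|m_0|\le m_\beta$, then $m_0$ is a stationary solution of the equation in which $f$ is replaced by its convex envelope. The solution of \eqref{Stefan} is stationary only if $|m_0|\equiv m_\beta$, by Lemma \ref{lem:apriori}(ii).
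\end{rmk}

The theorem says in particular that no droplet of a stable phase forms inside a metastable one. Bounds on the free energy cannot show this directly, because a droplet costs $O(\veps)$ while the free energy released by the flow is of order one. We control the \emph{rate} of dissipation instead. As long as this rate is bounded, every blow-up of $m^\veps$ at scale $\veps$ solves the stationary equation, and a continuity argument shows that it is a constant or an instanton. The linearization of \eqref{GL} at such a state is stable, with constants independent of $\veps$. This bounds the dissipation rate for a further time of order one. To repeat the step we use a Lyapunov functional for \eqref{Stefan}, which is available because the supercooling is always less than half of the latent heat.

\medskip

Several ideas are borrowed. Deducing the shape of a configuration from its dissipation is in the spirit of \cite{OR07}, \cite{BBMN12}. The passage from a spectral bound in $H^{-1}$ to nonlinear stability follows \cite{ABC94}, although we linearize at the exact solution and need no asymptotic expansion. The replacement of spin products by block averages is a quantitative form of the method of \cite{GPV88}.

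\medskip

Section \ref{sec:stefan} contains the a priori bounds and the uniqueness for \eqref{Stefan}. In Section \ref{sec:layer} we study configurations with bounded dissipation. Parts (a) and (b) of the theorem are proved in Section \ref{sec:sharp}, and part (c) in Section \ref{sec:particle}.

\medskip

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2(\T)$, and $\|\cdot\|_r$ for the norm of $L^r(\T)$. Integrals without a domain are over $\T$, and the subscripts $x$ and $t$ denote derivatives. The positive constants $c$ and $C$ may change from line to line and never depend on $\veps$ or $N$.

\section{A Priori Bounds and Uniqueness for the Stefan Problem}\label{sec:stefan}

Let $m$ be a strong solution on $[0,T]$. In this section $u_{xx}$ and $m_x$ are taken off the interfaces. There, $m_t=u_{xx}\in L^2$. Since $p$ and $sp$ are continuous and vanish on the interfaces, both belong to $H^1((0,T)\times\T)$. Comparing the singular parts of the distributions $\partial_tm$ and $\partial_{xx}u$ gives the third line of \eqref{Stefan} for almost every $t$. By Rolle's theorem, $u_x$ has a zero between any two neighboring interfaces, so
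\begin{equation}\label{agmon}
\|u_x\|_\infty^2\le2\|u_x\|\,\|u_{xx}\|.
\end{equation}

\begin{lem}\label{lem:apriori}
A strong solution satisfies
\begin{enumerate}[label=(\roman*)]
\item $\inf|m_0|\le|m|\le\sup|m_0|$;
\item $\frac{\dd}{\dd t}\int f(m)=-\int u_x^2/\sigma(m)$;
\item $\frac{\dd}{\dd t}\|u_x\|^2\le-\frac23\int\phi'(m)\,u_{xx}^2$.
\end{enumerate}
The functions differentiated in (ii) and (iii) are absolutely continuous.
\end{lem}

\noindent\textbf{Proof.} Let $\Phi$ have a locally Lipschitz derivative on $(m_*,1)$, with $\Phi'(m_\beta)=0$. Since $|m|=m_\beta+sp$, integration by parts between the interfaces gives
\[
\frac{\dd}{\dd t}\int\Phi(|m|)=-\int\Phi''(|m|)\,\phi'(m)\,m_x^2.
\]
We have $\inf|m_0|\le m_\beta\le\sup|m_0|$, so the choices $\Phi(r)=(r-\sup|m_0|)_+^2$ and $\Phi(r)=(\inf|m_0|-r)_+^2$ are allowed and yield (i). The choice $\Phi=f$ yields (ii), because $\phi'=\sigma f''$.

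\medskip

For (iii), map an interval $(z(t),z'(t))$ between neighboring interfaces affinely onto $(0,1)$. Then $u$ becomes a function in $L^2(0,T;H^2\cap H_0^1)\cap H^1(0,T;L^2)$, whose Dirichlet integral is therefore absolutely continuous. Differentiating it and changing variables back, we get
\[
\frac{\dd}{\dd t}\int_z^{z'}u_x^2=-2\int_z^{z'}\phi'(m)\,u_{xx}^2+\dot z\,u_x(z+)^2-\dot z'\,u_x(z'-)^2.
\]
Put $P_i=-s_iu_x(z_i+)$ and $Q_i=-s_iu_x(z_i-)$, so that $\dot z_i=(P_i-Q_i)/(2m_\beta)$. Summing over the intervals,
\begin{equation}\label{H1id}
\frac{\dd}{\dd t}\|u_x\|^2=-2\int\phi'(m)\,u_{xx}^2+\sum_{i=1}^k\frac{(P_i-Q_i)^2(P_i+Q_i)}{2m_\beta}.
\end{equation}
Only the terms with $P_i+Q_i>0$ matter. For such $i$, let $R_i=P_i\vee Q_i>0$. Since $(1-\theta)^2(1+\theta)\le\frac{32}{27}$ on $[-1,1]$, the $i$-th term is at most $16R_i^3/(27m_\beta)$.

Let $U_i$ be the interval from $z_i$ to the nearest zero of $u_x$, on the side where the maximum $R_i$ is attained. Because $R_i>0$, the function $|m|$ decreases along $U_i$, starting from $m_\beta$. Hence $\int_{U_i}|m_x|\le m_\beta-m_*<m_\beta$. Using $u_x=\phi'(m)m_x$ and the Cauchy--Schwarz inequality,
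\[
\frac23R_i^{3/2}\le\int_{U_i}|u_x|^{1/2}|u_{xx}|\le\Big(\int_{U_i}\phi'(m)\,u_{xx}^2\Big)^{1/2}\Big(\int_{U_i}|m_x|\Big)^{1/2}.
\]
So the $i$-th term in \eqref{H1id} is at most $\frac43\int_{U_i}\phi'(m)u_{xx}^2$. The intervals $U_i$ have disjoint interiors, and (iii) follows. \qed

\medskip

Together with \eqref{agmon}, the lemma gives
\begin{equation}\label{speed}
\sum_{i=1}^k\int_0^T|\dot z_i|^4\,\dd t\le C,
\end{equation}
where $C$ depends only on $\beta$ and $m_0$.

\begin{lem}\label{lem:unique}
Two strong solutions on $[0,T]$ with the same initial value coincide.
\end{lem}

\noindent\textbf{Proof.} Call them $m$ and $\wt m$, and let $\rho>0$ be a lower bound for their gaps. By continuity, it suffices to consider an interval $[0,T']$ on which $|z_i-\wt z_i|\le\rho/8$ for all $i$. Let $Y(t)=\int_0^t(u-\wt u)_x\,\dd t'$. Then $Y_x=m-\wt m$ and
\[
\frac{\dd}{\dd t}\|Y\|^2=-2\int(m-\wt m)(u-\wt u).
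\]
Let $\Omega(t)$ be the complement of the $k$ intervals between $z_i(t)$ and $\wt z_i(t)$. On $\Omega$ the two solutions are in the same phase, so the integrand is at least $cY_x^2$. Between $z_i$ and $\wt z_i$ we have $|u-\wt u|\le A|z_i-\wt z_i|$, where $A=\|u_x\|_\infty+\|\wt u_x\|_\infty$ belongs to $L^2(0,T)$ by \eqref{agmon}. Thus
\[
\frac{\dd}{\dd t}\|Y\|^2\le-c\|Y_x\|^2_{L^2(\Omega)}+CA\sum_i|z_i-\wt z_i|^2.
\]
Between $z_i$ and $\wt z_i$, the function $Y_x$ has a constant sign and $|Y_x|\ge2m_*$. The components of $\Omega$ have length at least $\rho/2$. Therefore
\[
m_*^2|z_i-\wt z_i|^2\le\sup_\Omega Y^2\le C\big(\|Y\|^2+\|Y\|\,\|Y_x\|_{L^2(\Omega)}\big).
\]
Young's inequality gives $\frac{\dd}{\dd t}\|Y\|^2\le C(1+A^2)\|Y\|^2$, so $Y=0$. \qed

\section{Configurations with Bounded Dissipation}\label{sec:layer}

For $m\in H^1(\T)$ with $|m|<1$, we define the local field, the chemical potential, the flux and the dissipation by
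\begin{equation}\label{defs}
\begin{split}
&g=J_\veps*m,\qquad\mu=\beta^{-1}\artanh m-g,\\
&j=j[m]=m_x-\sigma(m)g_x=\sigma(m)\mu_x,\qquad D_\veps(m)=\int\frac{j^2}{\sigma(m)}.
\end{split}
\end{equation}
Equation \eqref{GL} reads $m_t=j_x$. We use the following known properties of the instanton (see \cite{DOPT94a}, \cite{DOPT94b} and \cite[Chapter 8]{Pre09}).
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} The equation $q=\tanh(\beta J*q)$ has a smooth odd solution on $\R$ with $q'>0$ and $q(\pm\infty)=\pm m_\beta$. Both $m_\beta-|q|$ and $q'$ decay exponentially.
\item\label{I2} Every solution with these limits is a translate of $q$.
\item\label{I3} The operator $\bar Lv=v/\sigma(q)-J*v$ on $L^2(\R)$ satisfies $\bar Lq'=0$, and $\int_\R v\bar Lv\ge c\int_\R v^2$ for all $v$ orthogonal to $q'$.
\end{enumerate}

\subsection{Compactness}

Fix $k\ge2$, levels $m_*<a<m_\beta<b<1$, and numbers $\rho,M>0$. In the rest of this section, constants depend on these parameters and on $\beta$ and $J$. Let
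\[
\kappa=\tfrac12\min\big\{(J*q)'(y):\ |(J*q)(y)|\le a\big\}>0.
\]

\begin{defn}\label{def:A}
The class $\calA_\veps$ consists of all $m\in H^1(\T)$ such that
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $|m|\le b$ and $D_\veps(m)\le M$;
\item\label{A2} $\veps|g_x|\ge\kappa$ on $\{|g|<a\}$;
\item\label{A3} $g$ has exactly $k$ zeros, at mutual distances at least $\rho$.
\end{enumerate}
\end{defn}

By \ref{A2}, each component of $\{|g|<a\}$ is an interval of length at most $2a\veps/\kappa$, on which $g$ moves monotonically between $-a$ and $a$. In particular, each component contains one zero of $g$, and this zero is simple. The class $\calA_\veps$ is closed in $H^1(\T)$.

\medskip

We say that a sequence $m^\veps$ \emph{resolves} a profile $m=m_\beta s+p$ if there are points $z_i^\veps\to z_i$ such that
\begin{equation}\label{resolve}
\big\|m^\veps-q(d^\veps/\veps)-p\big\|_\infty\longrightarrow0.
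\end{equation}
Here $d^\veps$ is the distance to $\{z_1^\veps,\dots,z_k^\veps\}$, taken with the sign $s_i$ to the right of $z_i^\veps$.

\begin{lem}\label{lem:compact}
Let $m^\veps\in\calA_\veps$ along a sequence $\veps\to0$. Then a subsequence resolves a profile $m$ with $a\le|m|\le b$, the points $z_i^\veps$ being the zeros of $g^\veps$. Moreover, $\mu^\veps\to f'(m)$ uniformly and weakly in $H^1$.
\end{lem}

\noindent\textbf{Proof.} By \ref{A1}, $\mu^\veps$ is bounded in $H^1$. Along a subsequence, $\mu^\veps\to\mu$ uniformly and weakly in $H^1$, the zeros $z_i^\veps$ converge to points $z_i$, and the signs $s_i$ of $g_x^\veps(z_i^\veps)$ are constant. Let $x^\veps\to x$. The functions $g^\veps(x^\veps+\veps\,\cdot)$ are bounded in $C^2(\R)$, and $m^\veps=\tanh(\beta(g^\veps+\mu^\veps))$. So along a further subsequence, $m^\veps(x^\veps+\veps\,\cdot)$ converges locally uniformly to a solution of
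\begin{equation}\label{stat}
n=\tanh(\beta(G+\lambda)),\qquad G=J*n,\qquad|n|\le b,
\end{equation}
with $\lambda=\mu(x)$. We identify $n$ in the two possible regimes.

\medskip

\noindent\emph{Away from the zeros.} Suppose that a solution of \eqref{stat} has $G\ge a$ everywhere. From $\sup G\le\sup n=\tanh(\beta(\sup G+\lambda))$ we get $f'(\sup G)\le\lambda$. In the same way, $f'(\inf G)\ge\lambda$. Since $f'$ is strictly increasing on $[a,1)$, the function $G$ is constant. Hence $n\equiv m_+(\lambda)$, the unique root of $f'=\lambda$ in $[a,b]$. Likewise, $G\le-a$ forces $n\equiv m_-(\lambda)$, the root in $[-b,-a]$. By \ref{A2}, one of these two cases occurs whenever $|d^\veps(x^\veps)|/\veps\to\infty$.

\medskip

\noindent\emph{At a zero.} Let $x^\veps=z_i^\veps$ and, by symmetry, let $s_i=1$. Then $G(0)=0$, and $\pm G(y)\ge a$ when $\pm y$ is large. The previous case applies to all limits of translates of $n$ at infinity. Therefore $n(\pm\infty)=m_\pm:=m_\pm(\lambda)$, and $n'=\sigma(n)\,J'*n$ tends to $0$ at infinity. Multiplying $f'(n)-\lambda=G-n$ by $n'$ and integrating, we find
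\[
\big[f(n)-\lambda n\big]_{-R}^R=\frac12\big[n(G-n)\big]_{-R}^R+\frac12\int_{-R}^R\big(n'\,J*n-n\,J*n'\big).
\]
As $J$ is even, the last integral involves only the values of $n$ and $n'$ within distance $1$ of $\pm R$, and it tends to $0$ as $R\to\infty$. Thus $f(m_+)-\lambda m_+=f(m_-)-\lambda m_-$. If $\lambda>0$, the minimality of $f(m_\beta)$ and the convexity of $f$ on $[a,1)$ give
\[
f(m_-)-\lambda m_->f(m_\beta)-\lambda m_\beta\ge f(m_+)-\lambda m_+,
\]
a contradiction. The case $\lambda<0$ is symmetric. So $\mu(z_i)=0$, and $n=q$ by \ref{I2} and $G(0)=0$.

\medskip

Let $s$ be the limit of $\sgn g^\veps$, and put $m=m_\pm(\mu)$ on $\{s=\pm1\}$. Since $\mu\in H^1$ vanishes at the $z_i$ and $m_\pm(0)=\pm m_\beta$, this is a profile. The two cases show that the function in \eqref{resolve}, evaluated at $x^\veps$, tends to $0$ for every choice of the points $x^\veps$. This proves \eqref{resolve}. \qed

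\medskip

The next lemma is a partial converse, with strict inequalities.

\begin{lem}\label{lem:interior}
Suppose that $m^\veps\in H^1(\T)$ resolves a profile $m$ with $k$ interfaces, $a<\inf|m|$, $\sup|m|<b$ and $\gap(m)>\rho$, and that $D_\veps(m^\veps)<M$. Then $m^\veps$ lies in the interior of $\calA_\veps$ for small $\veps$.
\end{lem}

\noindent\textbf{Proof.} Let $x^\veps\to x$. If $|d^\veps(x^\veps)|/\veps\to\infty$, then \eqref{resolve} shows that $|m^\veps(x^\veps)|$ and $|g^\veps(x^\veps)|$ converge to $m_\beta+s(x)p(x)$, which lies in $(a,b)$. Near an interface, \eqref{resolve} and $p(z_i)=0$ give $m^\veps(z_i^\veps+\veps\,\cdot)\to s_iq$ locally uniformly. Hence $g^\veps(z_i^\veps+\veps\,\cdot)\to s_iJ*q$ in $C^1_{\mathrm{loc}}(\R)$. It follows that, for small $\veps$, we have $\|m^\veps\|_\infty<b$ and $\veps|g_x^\veps|>\kappa$ on the closed set $\{|g^\veps|\le a\}$, and that $g^\veps$ has exactly $k$ zeros, at mutual distances greater than $\rho$. These conditions and $D_\veps<M$ define an open subset of $\calA_\veps$. \qed

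\subsection{The Linearized Equation}

Let $m\in\calA_\veps$. We now write $z_i$ for the zeros of $g$, $s_i$ for the sign of $g_x(z_i)$, and $d$ for the signed distance to the zeros. Arguing by contradiction, we obtain two uniform statements from Lemma \ref{lem:compact} and its proof. First, for every $K$,
\begin{equation}\label{near}
\sup_{m\in\calA_\veps}\ \max_i\ \sup_{|y|\le K}\big|m(z_i+\veps y)-s_iq(y)\big|\longrightarrow0\quad\text{as}\quad\veps\to0.
\end{equation}
Second, there is $K_0\ge1$ such that, for small $\veps$ and all $m\in\calA_\veps$,
\begin{equation}\label{far}
\sgn(d)\,m\ge\tfrac12(a+m_*)\quad\text{on}\quad\{|d|\ge K_0\veps\}.
\end{equation}
On this set $\sigma(m)\le\theta:=\sigma(\frac12(a+m_*))<1$.

\medskip

The Hessian of the free energy at $m$ is the symmetric operator
\[
Lv=\frac{v}{\sigma(m)}-J_\veps*v,\qquad\text{and}\qquad Lm_x=\mu_x.
\]
Translating a layer costs almost no energy, so we treat these directions separately. Fix a smooth probability density $\psi$ supported in $(-1,1)$, and a smooth function $\chi$ that is supported in $(-\frac12,\frac12)$ and equals $1$ on $[-\frac14,\frac14]$. Let $\psi_i=\psi((\cdot-z_i)/\veps)$. By \eqref{near} and an integration by parts, $\int m_x\psi_i\to s_i\int_\R q'\psi\ne0$, uniformly on $\calA_\veps$. For $Y\in H^1(\T)$ we define
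\begin{equation}\label{decomp}
V_i=-\frac{\int Y_x\psi_i}{\int m_x\psi_i},\qquad V=\sum_{i=1}^kV_i\,\chi\Big(\frac{\cdot-z_i}{\rho}\Big),\qquad w=Y_x+Vm_x,
\end{equation}
and
\[
S=\|Y\|^{1/2}\|w\|^{1/2}+\|Y\|.
\]
Note that $\int w\psi_i=0$ for all $i$.

\begin{lem}\label{lem:decomp}
For small $\veps$, all $m\in\calA_\veps$ and all $Y\in H^1(\T)$,
\begin{enumerate}[label=(\roman*)]
\item $\|m_x\|_1\le C$ and $\|m_x\|^2\le C/\veps$;
\item $\langle Lw,w\rangle\ge c\|w\|^2$;
\item $\max_i|V_i|+\|Y\|_\infty\le CS$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof of (i).} By \eqref{defs}, \eqref{far} and $|g_x|\le C/\veps$,
\[
|m_x|\le|j|+\theta\,J_\veps*|m_x|+C\veps^{-1}\ind_{\{|d|<K_0\veps\}}.
\]
Take the $L^1$ norm or the $L^2$ norm, and absorb the middle term.

\medskip

\noindent\textbf{Proof of (ii).} If $v\in L^2(\R)$ and $\int_\R v\psi=0$, write $v=v^\perp+\alpha q'$ with $v^\perp$ orthogonal to $q'$. Then $\alpha=-\int_\R v^\perp\psi/\int_\R q'\psi$, so $\int_\R v^2\le C\int_\R(v^\perp)^2$. By \ref{I3}, $\int_\R v\bar Lv\ge c_1\int_\R v^2$ for some $c_1>0$.

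For $K\ge K_0$, choose smooth functions with $\zeta_0^2+\dots+\zeta_k^2=1$ and $|\zeta_i'|\le C/(K\veps)$, such that for $i\ge1$ the function $\zeta_i$ equals $1$ within distance $K\veps$ of $z_i$ and vanishes beyond distance $2K\veps$. Then
\[
\langle Lw,w\rangle=\sum_{i=0}^k\langle L\zeta_iw,\zeta_iw\rangle-\frac12\sum_{i=0}^k\iint J_\veps(x-y)\big(\zeta_i(x)-\zeta_i(y)\big)^2w(x)w(y)\,\dd x\,\dd y,
\]
and the last sum has modulus at most $CK^{-2}\|w\|^2$. By \eqref{far}, $\langle L\zeta_0w,\zeta_0w\rangle\ge(\theta^{-1}-1)\|\zeta_0w\|^2$. For $i\ge1$ we have $\int\zeta_iw\psi_i=0$, so \eqref{near} and rescaling give $\langle L\zeta_iw,\zeta_iw\rangle\ge(c_1-o(1))\|\zeta_iw\|^2$. Take $K$ large and then $\veps$ small.

\medskip

\noindent\textbf{Proof of (iii).} We claim that, for every $r\in(0,\rho/4]$,
\begin{equation}\label{trace}
|V_i|\le C\big(r^{1/2}\|w\|+r^{-1/2}\|Y\|\big).
\end{equation}
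If $r\le2K_0\veps$, this holds because $|V_i|\le C|\int Y\psi_i'|\le C\veps^{-1/2}\|Y\|$. If $r>2K_0\veps$, we use that $(Y+V_im)_x=w$ within distance $\rho/4$ of $z_i$. The averages of $Y+V_im$ over $z_i+[\frac r2,r]$ and $z_i-[\frac r2,r]$ therefore differ by at most $Cr^{1/2}\|w\|$. The averages of $Y$ over these intervals are bounded by $Cr^{-1/2}\|Y\|$, and those of $m$ differ by at least $2m_*$ by \eqref{far}. This proves \eqref{trace}.

On all of $\T$ we have $(Y+Vm)_x=w+V_xm$. So the oscillation of $Y$ on an interval of length $r$ is at most $r^{1/2}\|w\|+C\max_i|V_i|$. Hence $\|Y\|_\infty$ also satisfies the bound \eqref{trace}. Take $r=\frac\rho4\wedge\frac{\|Y\|}{\|w\|}$. \qed

\medskip

The derivative of the flux at $m$ in the direction $v$ is
\begin{equation}\label{linflux}
v_x-\sigma(m)\,J_\veps*v_x-\sigma'(m)\,g_xv=\sigma(m)(Lv)_x+\sigma'(m)\,\mu_xv.
\end{equation}
Suppose that $m$ solves \eqref{GL} and that $Y_t$ equals \eqref{linflux} with $v=Y_x$. Then the time derivative of $\int Y^2/\sigma(m)$ is
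\begin{equation}\label{Qdef}
\calQ(Y):=-2\langle LY_x,Y_x\rangle+\int\frac{\sigma'(m)}{\sigma(m)^2}\big(2jYY_x-j_xY^2\big).
\end{equation}
For $m\in\calA_\veps\cap H^2$, let $V^\circ_i$, $V^\circ$ and $w^\circ$ be the quantities \eqref{decomp} for $Y=j$. Since $\|j\|\le C$, Lemma \ref{lem:decomp}(iii) gives
\begin{equation}\label{Abound}
A:=1+\|j\|_\infty+\max_i|V_i^\circ|\le C\big(1+\|w^\circ\|^{1/2}\big).
\end{equation}
The following estimate is used both for the equation and for the particle system.

\begin{prop}\label{prop:Q}
For small $\veps$, all $m\in\calA_\veps\cap H^2$ and all $Y\in H^1(\T)$,
\[
\calQ(Y)\le-c\|w\|^2+C\,\Gamma\,\|Y\|^2,\qquad\text{where}\quad\Gamma:=1+\|w^\circ\|^{4/3}.
\]
\end{prop}

\noindent\textbf{Proof.} From $Lm_x=\mu_x$ we get
\[
L(Vm_x)=V\mu_x+R,\qquad R(x)=\int J_\veps(x-y)\big(V(x)-V(y)\big)m_x(y)\,\dd y.
\]
An integration by parts and $|m|\le1$ show that $\|R\|_\infty\le C\|V_x\|_\infty\le CS$. Since $\|\mu_x\|\le C$ and $\|\mu_x\|_\infty\le CA$, it follows that $\|L(Vm_x)\|\le CS$ and $\|L(Vm_x)\|_\infty\le CAS$. We insert $Y_x=w-Vm_x$ and $j_x=w^\circ-V^\circ m_x$ into \eqref{Qdef}, and we estimate each factor $m_x$ in $L^1$. By Lemma \ref{lem:decomp},
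\begin{align*}
\langle LY_x,Y_x\rangle&\ge c\|w\|^2-CS\|w\|-CAS^2,\\
\int|jYY_x|&\le CS\|w\|+CAS^2,\\
\int|j_x|Y^2&\le C\|w^\circ\|\,\|Y\|S+CAS^2.
\end{align*}
For every $\vartheta>0$, Young's inequality gives
\begin{align*}
S\|w\|&\le\vartheta\|w\|^2+C_\vartheta\|Y\|^2,\\
AS^2&\le\vartheta\|w\|^2+C_\vartheta A^2\|Y\|^2,\\
\|w^\circ\|\,\|Y\|S&\le\vartheta\|w\|^2+C_\vartheta\Gamma\|Y\|^2.
\end{align*}
Finally, $A^2\le C\Gamma$ by \eqref{Abound}. Choose $\vartheta$ small. \qed

\section{Sharp Interface Limit}\label{sec:sharp}

\begin{ass}\label{ass}
The functions $m_0^\veps\in H^1(\T)$ resolve the profile $m_0$, and $\limsup_{\veps\to0}D_\veps(m_0^\veps)<\infty$.
\end{ass}

The data \eqref{data} satisfy this assumption. Indeed, let $q^\veps=q(d_0/\veps)$. By \ref{I1}, the flux $j[q^\veps]$ vanishes near the interfaces and is exponentially small in $1/\veps$ elsewhere. Moreover,
\[
j[m_0^\veps]=j[q^\veps]+\big(\sigma(q^\veps)-\sigma(m_0^\veps)\big)J_\veps*q^\veps_x+(p_0)_x-\sigma(m_0^\veps)\,J_\veps*(p_0)_x.
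\]
Since $|p_0|\le C|d_0|^{1/2}$, the second term is at most $C\veps^{-1}|d_0|^{1/2}e^{-c|d_0|/\veps}$, which is bounded in $L^2$. So are the last two terms.

\medskip

For fixed $\veps$, equation \eqref{GL} is a semilinear parabolic equation whose nonlocal coefficient $g_x$ is smooth and bounded, and the constants $\pm1$ are barriers. It has a unique solution $m^\veps\in C([0,\infty);H^1)$ starting from $m_0^\veps$. This solution is smooth for $t>0$ and satisfies $|m^\veps|<1$ (cf.~\cite{GL98}). Moreover,
\begin{equation}\label{energy}
\frac{\dd}{\dd t}F_\veps(m^\veps)=-D_\veps(m^\veps),\qquad F_\veps(m):=\int f(m)+\frac14\iint J_\veps(x-y)\big(m(x)-m(y)\big)^2\,\dd x\,\dd y.
\end{equation}

Fix $T<\infty$ and $\rho<\gap(m_0)$. In Definition \ref{def:A}, we take $m_*<a<\inf|m_0|$, $\sup|m_0|<b<1$ and $M=M_0+2$, where
\[
M_0=\limsup_{\veps\to0}D_\veps(m_0^\veps)\ \vee\ \frac{\|\partial_x\phi(m_0)\|^2}{\sigma(b)}.
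\]
By Lemma \ref{lem:interior}, $m_0^\veps$ lies in the interior of $\calA_\veps$ for small $\veps$. Let $T_\veps\in(0,T]$ be the largest time such that $m^\veps(t)\in\calA_\veps$ for all $t\le T_\veps$.

\begin{thm}\label{thm:trap}
Let Assumption \ref{ass} hold. Every sequence $\veps\to0$ has a subsequence along which $T_\veps\to T_0>0$ and the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\int_0^{T_\veps}\|w^\circ\|^2\,\dd t\le C$.
\item There is a strong solution $m$ on $[0,T_0]$ starting from $m_0$ such that $m^\veps(t_\veps)$ resolves $m(t)$ whenever $t_\veps\in[0,T_\veps]$ and $t_\veps\to t$. The points $z_i^\veps$ in \eqref{resolve} are the zeros of $g^\veps(t_\veps)$.
\item Either $\gap(m(T_0))=\rho$, or $T_\veps=T$ for all small $\veps$.
\end{enumerate}
\end{thm}

\noindent\textbf{Proof of (i).} The derivative $j^\veps_t$ equals \eqref{linflux} with $v=m^\veps_t=j^\veps_x$. Hence $\frac{\dd}{\dd t}D_\veps(m^\veps)=\calQ(j^\veps)$. On $(0,T_\veps]$, Proposition \ref{prop:Q} with $Y=j^\veps$ yields
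\begin{equation}\label{Dineq}
\frac{\dd}{\dd t}D_\veps(m^\veps)\le-c\|w^\circ\|^2+C\big(1+\|w^\circ\|^{4/3}\big)\le-\frac c2\|w^\circ\|^2+C.
\end{equation}
Integrating gives (i).

\medskip

\noindent\textbf{Proof of (ii).} Pass to a subsequence with $T_\veps\to T_0\in[0,T]$. We prove that $T_0>0$ together with (iii). By (i) and \eqref{Abound}, the functions $\|j^\veps\|_\infty$ and $V_i^\circ$ are bounded in $L^4(0,T_\veps)$. The zeros of $g^\veps$ satisfy $\dot z_i^\veps=-g^\veps_t/g^\veps_x$, where $|g_x^\veps|\ge\kappa/\veps$ and $|g_t^\veps|=|J_\veps'*j^\veps|\le C\|j^\veps\|_\infty/\veps$. So they are bounded in $W^{1,4}(0,T_\veps)$. Also $\|m_t^\veps\|_{H^{-1}}\le\|j^\veps\|\le C$. Along a further subsequence, $z_i^\veps(\cdot\wedge T_\veps)$ converges uniformly to some $z_i\in W^{1,4}$, and $m^\veps(\cdot\wedge T_\veps)$ converges in $C([0,T];H^{-1})$ to some $m$ with $m(0)=m_0$.

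Let $t_\veps\in[0,T_\veps]$ tend to $t$. Lemma \ref{lem:compact} applies to every subsequence of $m^\veps(t_\veps)$, and the profile that it produces must be $m(t)$. Thus $m(t)$ is a profile with interfaces $z_i(t)$, it is resolved by $m^\veps(t_\veps)$, and $\mu^\veps(t_\veps)\to\mu(t):=f'(m(t))$ uniformly. Since the times $t_\veps$ are arbitrary, $\mu$ is continuous on $[0,T_0]\times\T$. It is also bounded in $H^1(\T)$. The same then holds for $p$.

Suppose that $T_0>0$, and let $T'<T_0$. On $(0,T')\times\T$ we have $m^\veps\to m$ boundedly and almost everywhere, and $\mu_x^\veps\to\mu_x$ weakly in $L^2$. Hence $j^\veps\to\sigma(m)\mu_x=u_x$ weakly, and $m_t=u_{xx}$ in the sense of distributions. Next,
\[
(j^\veps+V^\circ m^\veps)_x=w^\circ+V^\circ_xm^\veps
\]
is bounded in $L^2((0,T')\times\T)$. Taking weak limits of the $V_i^\circ$, we find $\bar V\in L^4(0,T';C^1(\T))$ with $u_x+\bar Vm\in L^2(0,T';H^1)$. The bounds do not depend on $T'$. Off the interfaces, $m_x\in L^\infty(0,T_0;L^2)$, and therefore $u_{xx}\in L^2$ there. So $m$ is a strong solution on $[0,T_0]$.

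\medskip

\noindent\textbf{Proof of (iii).} We first show that
\begin{equation}\label{restart}
\limsup_{\veps\to0}D_\veps(m^\veps(T_\veps))\le M_0.
\end{equation}
If $T_0=0$, this follows from \eqref{Dineq}. Otherwise, let $0<\tau<T_0$. By (ii), $m^\veps(t_\veps)\to m(t)$ in $L^2$, so $F_\veps(m^\veps(t_\veps))\to\int f(m(t))$. Using \eqref{energy} and the three parts of Lemma \ref{lem:apriori},
\[
\int_{T_\veps-\tau}^{T_\veps}D_\veps(m^\veps)\,\dd t\longrightarrow\int f(m(T_0-\tau))-\int f(m(T_0))=\int_{T_0-\tau}^{T_0}\int\frac{u_x^2}{\sigma(m)}\le\tau M_0.
\]
By \eqref{Dineq}, the left-hand side is at least $\tau D_\veps(m^\veps(T_\veps))-C\tau^2$. Letting $\veps\to0$ and then $\tau\to0$ gives \eqref{restart}.

We have $\gap(m(T_0))\ge\rho$, and Lemma \ref{lem:apriori}(i) gives $a<\inf|m(T_0)|$ and $\sup|m(T_0)|<b$. If $\gap(m(T_0))>\rho$, then \eqref{restart} and Lemma \ref{lem:interior} put $m^\veps(T_\veps)$ in the interior of $\calA_\veps$ for small $\veps$. This forces $T_\veps=T$. In both cases $T_0>0$, because $\gap(m_0)>\rho$. \qed

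\medskip

\noindent\textbf{Proof of parts (a) and (b) of the main theorem.} Theorem \ref{thm:trap} for the data \eqref{data} gives a strong solution on some time interval. By Lemma \ref{lem:unique}, all strong solutions are restrictions of a single one. Let $T^*$ be the supremum of their final times.

Suppose that $T^*<\infty$, and apply Theorem \ref{thm:trap} with $T>T^*$. For every small $\rho$, the solution reaches a gap equal to $\rho$. So the gap, which is positive and continuous, has infimum zero on $[0,T^*)$. By \eqref{speed}, the interfaces have limits at $T^*$. Hence the gap tends to zero as $t\uparrow T^*$. If $k=2$, one of the two phases then disappears, and conservation of mass and Lemma \ref{lem:apriori}(i) give $|\int m_0|\ge\inf|m_0|>m_*$. This proves (a).

For (b), let $T<T^*$ and choose $\rho<\min_{t\le T}\gap(m(t))$. By uniqueness, the solution in Theorem \ref{thm:trap}(ii) is $m$, so the first alternative in (iii) cannot occur. As the sequence was arbitrary, $T_\veps=T$ for all small $\veps$, and $m^\veps(t_\veps)$ resolves $m(t)$ whenever $t_\veps\to t$ in $[0,T]$. Since $p$ and the $z_i$ are continuous, this is the uniform convergence claimed in (b). \qed

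\section{Large System Limit}\label{sec:particle}

Fix $T<T^*$ and let $\veps=\ell/N$. From the previous section we know that, for large $N$,
\begin{equation}\label{input}
m^\veps(t)\in\calA_\veps\quad\text{for all }t\le T,\qquad\int_0^T\Gamma(t)\,\dd t\le C,
\end{equation}
where $\Gamma(t)$ is the deterministic quantity of Proposition \ref{prop:Q} for $m^\veps(t)$. We show that $m^\veps$ is stable under perturbations of size $\veps^2$ in $H^{-1}$, and that the spin system is such a perturbation.

\subsection{Nonlinear Stability}

\begin{lem}\label{lem:nonlin}
There is $c_0\in(0,1]$ such that the following holds for small $\veps$. If $m\in\calA_\veps\cap H^2$, $Y\in H^2(\T)$, $\|Y_x\|_\infty\le4$ and $\|Y\|\le c_0\veps^2$, then
\begin{equation}\label{nonlin}
2\int\frac{Y}{\sigma(m)}\big(j[m+Y_x]-j[m]\big)-\int\frac{\sigma'(m)}{\sigma(m)^2}\,j_xY^2\le C\,\Gamma\,\|Y\|^2.
\end{equation}
Here $j[n]=n_x-\sigma(n)J_\veps*n_x$ for any $n\in H^1(\T)$.
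\end{lem}

\noindent\textbf{Proof.} Let $v=Y_x$. The difference $j[m+v]-j[m]$ is the sum of \eqref{linflux} and
\[
R=\beta v^2g_x-\big(\sigma(m+v)-\sigma(m)\big)J_\veps'*v,
\]
and $\|R\|_1\le C\veps^{-1}\|v\|^2$. So the left-hand side of \eqref{nonlin} is at most $\calQ(Y)+C\veps^{-1}S\|v\|^2$. From $v=w-Vm_x$, Lemma \ref{lem:decomp} and $\|v\|\le4$, we get
\[
\|v\|^2\le C\big(1\wedge\|w\|^2+\veps^{-1}S^2\big).
\]
The assumption $\|Y\|\le c_0\veps^2$ gives
\begin{align*}
\veps^{-1}S\,\big(1\wedge\|w\|^2\big)&\le c_0^{1/2}\big(\|w\|^{1/2}+1\big)\big(1\wedge\|w\|^2\big)\le2c_0^{1/2}\|w\|^2,\\
\veps^{-2}S^3&\le Cc_0\big(\|Y\|^{1/2}\|w\|^{3/2}+\|Y\|^2\big)\le Cc_0\big(\|w\|^2+\|Y\|^2\big).
\end{align*}
For small $c_0$, the terms in $\|w\|^2$ are absorbed by Proposition \ref{prop:Q}. \qed

\subsection{The Microscopic Flux}

We average the spins over blocks of about $K:=\ell^{2/3}$ sites. Let $\delta=K/N=\veps\ell^{-1/3}$, let $\xi_\delta$ be a smooth mollifier supported in $[-\delta,\delta]$, and put
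\[
n=\xi_\delta*\eta^N,\qquad g^N=J_\veps*\eta^N.
\]
Let $x_i=(i+1)/N$ and $e_i(x)=(N^{-1}-|x-x_i|)_+$, so that $e_i'=\ind_{I_i}-\ind_{I_{i+1}}$. The weights $\omega_i=N\xi_\delta*e_i$ satisfy $\sum_i\omega_i=1$ and $0\le\omega_i\le C/K$, and $\omega_i$ vanishes beyond distance $2\delta$ from $x_i$. An exchange at the bond $(i,i+1)$ adds $(\eta_{i+1}-\eta_i)e_i'$ to $\eta^N$. It therefore adds $N^{-1}(\eta_{i+1}-\eta_i)\omega_i'$ to $n$. The drift of $n$ is thus the spatial derivative of
\[
j^N:=\sum_iNc_i(\eta)(\eta_{i+1}-\eta_i)\,\omega_i.
\]

\begin{lem}\label{lem:flux}
For every initial law of the spins with full support,
\[
\E\Big[\int_0^T\big\|j^N-j[n]\big\|^2\,\dd t\Big]\le C\veps^{-2}\ell^{-2/3}.
\]
\end{lem}

\noindent\textbf{Proof.} \emph{Expansion of the rates.} We have $\int e_i=N^{-2}$, $|g^N_x|\le C\veps^{-1}$ and $|g_{xx}^N|\le C\veps^{-2}$. Hence
\begin{align*}
H(\eta^{i,i+1})-H(\eta)&=N(\eta_{i+1}-\eta_i)\int g_x^Ne_i+O(\ell^{-3})\\
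&=N^{-1}(\eta_{i+1}-\eta_i)\,g_x^N(x_i)+O(\ell^{-2}).
\end{align*}
It follows that $|c_i-1|\le C/\ell$ and
\[
Nc_i\,(\eta_{i+1}-\eta_i)=N(\eta_{i+1}-\eta_i)-\beta(1-\eta_i\eta_{i+1})\,g_x^N(x_i)+O(\veps^{-1}\ell^{-1}).
\]
The sum $\sum_iN(\eta_{i+1}-\eta_i)\omega_i$ is the convolution of $n_x$ with a probability density supported in $[-\frac1N,\frac1N]$. So it equals $n_x+O(N^{-1}\delta^{-2})$. On the support of $\omega_i$, we have $g_x^N(x_i)=J_\veps*n_x+O(\delta\veps^{-2})$. Both errors are $O(\veps^{-1}\ell^{-1/3})$. Therefore
\begin{equation}\label{W}
|j^N-j[n]|\le C\veps^{-1}\big(\ell^{-1/3}+|W|\big),\qquad W:=\sum_i\omega_i\,\eta_i\eta_{i+1}-n^2.
\end{equation}

\medskip

\noindent\emph{Entropy bound.} Let $\pi$ be the uniform measure on spin configurations, and let $h_t^2$ be the density of the law of $\eta(t)$ with respect to $\pi$. Write $\nabla_ih(\eta)=h(\eta^{i,i+1})-h(\eta)$ and $\calD_i(h)=\E_\pi[(\nabla_ih)^2]$. From $\log r\le r-1$ and $2\E_\pi[h\nabla_ih]=-\calD_i(h)$, we get
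\[
\frac{\dd}{\dd t}\E_\pi[h_t^2\log h_t^2]\le2N^2\sum_i\E_\pi[c_ih_t\nabla_ih_t]\le N^2\sum_i\Big(-\frac12\calD_i(h_t)+\frac C{\ell^2}\Big).
\]
The entropy on the left takes values in $[0,N\log2]$. Hence
\begin{equation}\label{dirichlet}
\int_0^T\sum_i\calD_i(h_t)\,\dd t\le CN\ell^{-2}.
\end{equation}

\medskip

\noindent\emph{Replacement.} Fix $x$ and $t$, and write $h=h_t$, $W=W(x)$ and $\omega_i=\omega_i(x)$. Let $\|\cdot\|_\pi$ be the norm of $L^2(\pi)$. Since $n(x)=\sum_l\omega_l\eta_l+O(1/K)$,
\[
W=\sum_i\sum_{l\notin\{i,i+1\}}\omega_i\omega_l\,\eta_i(\eta_{i+1}-\eta_l)+O(1/K).
\]
Take $i$ and $l$ in this sum with $\omega_i\omega_l\ne0$, and let $X$ be the map that exchanges the spins at $i+1$ and $l$. This map preserves $\pi$, reverses the sign of $\eta_i(\eta_{i+1}-\eta_l)$, and changes $W$ by at most $C/K$. Consequently,
\begin{align*}
\E_\pi\big[h^2W\eta_i(\eta_{i+1}-\eta_l)\big]&\le\E_\pi\big[|h^2W-(h^2W)\circ X|\big]\\
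&\le2\|h-h\circ X\|_\pi\|hW\|_\pi+C/K.
\end{align*}
The map $X$ is a product of at most $CK$ nearest neighbor exchanges, in which each bond is used at most twice. Hence $\|h-h\circ X\|_\pi^2\le CK\calD^x(h)$, where $\calD^x$ is the sum of the $\calD_i$ with $|x_i-x|\le3\delta$. Summing over $i$ and $l$ and using Young's inequality, we obtain
\[
\E[W(x)^2]=\|hW\|_\pi^2\le C\big(K\calD^x(h_t)+K^{-1}\big).
\]
Integrating over $x$ and $t$ and using \eqref{dirichlet} gives
\[
\E\Big[\int_0^T\|W\|^2\,\dd t\Big]\le C\big(K\delta N\ell^{-2}+K^{-1}\big)=C\ell^{-2/3}.
\]
With \eqref{W}, this proves the lemma. \qed

\subsection{Convergence}

\noindent\textbf{Proof of part (c) of the main theorem.} The quantity $\gamma=\int(\eta^N-m^\veps)$ does not depend on time, and $\E[\gamma^2]\le1/N$. Let $Y(0)$ be the primitive of $n(0)-\gamma-m_0^\veps$ with mean zero. The independence of the initial spins gives
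\[
\E\big[\|Y(0)\|^2\big]\le C(N^{-1}+\delta^2)\le C\ell^{-2/3}.
\]
For $t>0$, let $Y$ move with velocity $-j[m^\veps]$ between the exchanges, and let it jump by $N^{-1}(\eta_{i+1}-\eta_i)\omega_i$ at each exchange across the bond $(i,i+1)$. Then
\[
Y_x=n-\gamma-m^\veps\qquad\text{and}\qquad\|Y_x\|_\infty\le4
\]
at all times. The drift of $Y$ is $j[m^\veps+Y_x]-j[m^\veps]+R^N$, where $R^N=j^N-j[n-\gamma]$. Since $|j[n]-j[n-\gamma]|\le C|\gamma|/\veps$, Lemma \ref{lem:flux} yields
\[
\E\Big[\int_0^T\|R^N\|^2\,\dd t\Big]\le C\veps^{-2}\ell^{-2/3}.
\]

Let $\calE(t)=\int Y^2/\sigma(m^\veps)$, which is comparable to $\|Y\|^2$, and let $\tau=\inf\{t\ge0:\|Y(t)\|>c_0\veps^2\}$. By Dynkin's formula, the drift of $\calE$ is the sum of three terms: the left-hand side of \eqref{nonlin}, the term $2\int YR^N/\sigma(m^\veps)$, and the contribution of the squared jumps,
\[
\sum_ic_i\,(\eta_{i+1}-\eta_i)^2\int\frac{\omega_i^2}{\sigma(m^\veps)}\le\frac CK.
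\]
By Lemma \ref{lem:nonlin}, before time $\tau\wedge T$ this drift is at most $C(\Gamma\calE+\|R^N\|^2+\ell^{-2/3})$. We multiply $\calE$ by $\exp(-C\int_0^t\Gamma)$, stop at $\tau\wedge T$, and use \eqref{input}. The result is $\E[\calE(\tau\wedge T)]\le C\veps^{-2}\ell^{-2/3}$. By Markov's inequality,
\begin{equation}\label{prob}
\bP(\tau\le T)\le C\veps^{-6}\ell^{-2/3}=C\big(N^{9/10}/\ell\big)^{20/3}\longrightarrow0.
\end{equation}

Now $g^N-g^\veps=(g^N-\xi_\delta*g^N)+\gamma+J_\veps'*Y$. On the event $\{\tau>T\}$, it follows that for all $t\le T$,
\[
\|g^N-g^\veps\|_\infty+\veps\|g_x^N-g_x^\veps\|_\infty\le C\big(\delta/\veps+|\gamma|+\veps^{-3/2}\|Y\|\big)\le C\big(\ell^{-1/3}+|\gamma|+\veps^{1/2}\big).
\]
The right-hand side tends to $0$ in probability. When it is smaller than $a\wedge\kappa$, property \ref{A2} of $m^\veps(t)$ shows that $g^N(t)$ has exactly one zero in each of the $k$ components of $\{|g^\veps(t)|<a\}$, and no other zeros. These components have length $O(\veps)$, so the statement about the zeros follows from part (b). Finally, $\|\eta^N-g^N\|_{H^{-1}}\le C\veps$, and $g^\veps(t)\to m(t)$ in $L^2$ uniformly on $[0,T]$ by part (b). This gives the convergence in $H^{-1}$. \qed

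\section{Conclusions and Extensions}\label{sec:conc}

The theorem answers both questions from the introduction. A Stefan problem with two metastable phases does describe the Giacomin--Lebowitz model and the spin system behind it. On the other hand, the jumps that can occur in the linear prototype of \cite{BS22} are absent, and the solution is unique. The absence of jumps has a thermodynamic reason. In a metastable phase, the magnetization differs from its equilibrium value by less than $m_\beta-m_*$, while the latent heat is $2m_\beta$. The ratio is below $1/2$ at every temperature, and the proof of Lemma \ref{lem:apriori}(iii) needs only that it is below $3/4$.

\medskip

Three limitations remain. First, we do not follow $m^\veps$ through a collision of interfaces. This would require deciding whether the collision removes the thin phase completely or leaves a nucleus that can grow again. For two interfaces with $|\int m_0|\le m_*$ there is no collision, and the convergence holds on every finite time interval.

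\medskip

Second, we do not claim that the exponent $9/10$ is optimal. Heuristically, thermal fluctuations create droplets at a rate that is exponentially small in $\ell$. This suggests that part (c) should hold whenever $\log N\ll\ell\ll N$. A proof would have to replace the global estimate \eqref{prob} by a local one.

\medskip

Third, our results are one-dimensional. Part (b) applies to planar solutions of the Giacomin--Lebowitz equation on $\T^d$ with a radially non-increasing kernel, since these solve \eqref{GL} with the marginal kernel. For $d\ge2$, however, an interface between two metastable phases is subject to the Mullins--Sekerka instability \cite{MS64}. We therefore do not expect an analogue of the theorem for general smooth interfaces.

\begin{thebibliography}{DOPT94b}

\bibitem[ABC94]{ABC94} N.~D.~Alikakos, P.~W.~Bates, and X.~Chen. Convergence of the Cahn--Hilliard equation to the Hele-Shaw model. \emph{Arch. Rational Mech. Anal.} 128 (1994), 165--205.

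\bibitem[BS22]{BS22} G.~Baker and M.~Shkolnikov. A singular two-phase Stefan problem and particles interacting through their hitting times. arXiv:2203.06003 (2022).

\bibitem[BBMN12]{BBMN12} G.~Bellettini, L.~Bertini, M.~Mariani, and M.~Novaga. Convergence of the one-dimensional Cahn--Hilliard equation. \emph{SIAM J. Math. Anal.} 44 (2012), 3458--3480.

\bibitem[BBR99]{BBR99} L.~Bertini, P.~Butt\`a, and B.~R\"udiger. Interface dynamics and Stefan problem from a microscopic conservative model. \emph{Rend. Mat. Appl.} 19 (1999), 547--581.

\bibitem[CCO99]{CCO99} E.~A.~Carlen, M.~C.~Carvalho, and E.~Orlandi. Algebraic rate of decay for the excess free energy and stability of fronts for a nonlocal phase kinetics equation with a conservation law.~I. \emph{J. Stat. Phys.} 95 (1999), 1069--1117.

\bibitem[CS96]{CS96} L.~Chayes and G.~Swindle. Hydrodynamic limits for one-dimensional particle systems with moving boundaries. \emph{Ann. Probab.} 24 (1996), 559--598.

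\bibitem[CDP17]{CDP17} M.~Colangeli, A.~De Masi, and E.~Presutti. Particle models with self sustained current. \emph{J. Stat. Phys.} 167 (2017), 1081--1111. arXiv:1606.04920.

\bibitem[DNS22]{DNS22} F.~Delarue, S.~Nadtochiy, and M.~Shkolnikov. Global solutions to the supercooled Stefan problem with blow-ups: regularity and uniqueness. \emph{Probab. Math. Phys.} 3 (2022), 171--213.

\bibitem[DOPT94a]{DOPT94a} A.~De Masi, E.~Orlandi, E.~Presutti, and L.~Triolo. Stability of the interface in a model of phase separation. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 124 (1994), 1013--1022.

\bibitem[DOPT94b]{DOPT94b} A.~De Masi, E.~Orlandi, E.~Presutti, and L.~Triolo. Uniqueness and global stability of the instanton in nonlocal evolution equations. \emph{Rend. Mat. Appl.} 14 (1994), 693--723.

\bibitem[DPT11]{DPT11} A.~De Masi, E.~Presutti, and D.~Tsagkarogiannis. Fourier law, phase transitions and the stationary Stefan problem. \emph{Arch. Ration. Mech. Anal.} 201 (2011), 681--725.

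\bibitem[Gia91]{Gia91} G.~Giacomin. Van der Waals limit and phase separation in a particle model with Kawasaki dynamics. \emph{J. Stat. Phys.} 65 (1991), 217--234.

\bibitem[GL97]{GL97} G.~Giacomin and J.~L.~Lebowitz. Phase segregation dynamics in particle systems with long range interactions I: Macroscopic limits. \emph{J. Stat. Phys.} 87 (1997), 37--61.

\bibitem[GL98]{GL98} G.~Giacomin and J.~L.~Lebowitz. Phase segregation dynamics in particle systems with long range interactions II: Interface motion. \emph{SIAM J. Appl. Math.} 58 (1998), 1707--1729.

\bibitem[GPV88]{GPV88} M.~Z.~Guo, G.~C.~Papanicolaou, and S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118 (1988), 31--59.

\bibitem[KMW24]{KMW24} I.~Kim, A.~Mellet, and J.~S.-H.~Wu. Aggregation-diffusion phenomena: from microscopic models to free boundary problems. arXiv:2401.01840 (2024).

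\bibitem[LV06]{LV06} C.~Landim and G.~Valle. A microscopic model for Stefan's melting and freezing problem. \emph{Ann. Probab.} 34 (2006), 779--803.

\bibitem[MS64]{MS64} W.~W.~Mullins and R.~F.~Sekerka. Stability of a planar interface during solidification of a dilute binary alloy. \emph{J. Appl. Phys.} 35 (1964), 444--451.

\bibitem[Mun25]{Mun25} S.~Munoz. Free boundary regularity and well-posedness of physical solutions to the supercooled Stefan problem. arXiv:2506.18741 (2025).

\bibitem[OR07]{OR07} F.~Otto and M.~G.~Reznikoff. Slow motion of gradient flows. \emph{J. Differential Equations} 237 (2007), 372--420.

\bibitem[Peg89]{Peg89} R.~L.~Pego. Front migration in the nonlinear Cahn--Hilliard equation. \emph{Proc. Roy. Soc. London Ser. A} 422 (1989), 261--278.

\bibitem[Pre09]{Pre09} E.~Presutti. \emph{Scaling Limits in Statistical Mechanics and Microstructures in Continuum Mechanics}. Springer, 2009.

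\bibitem[Rez90]{Rez90} F.~Rezakhanlou. Hydrodynamic limit for a system with finite range interactions. \emph{Comm. Math. Phys.} 129 (1990), 445--480.

\bibitem[Yau94]{Yau94} H.-T.~Yau. Metastability of Ginzburg--Landau model with a conservation law. \emph{J. Stat. Phys.} 74 (1994), 63--90.

\end{thebibliography}

\end{document}
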